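\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\Tight}{\mathrm{Tight}}

\title{The Directed Spanning Forest in symmetric spaces:\\ coalescence, rank and a phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
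\maketitle

\begin{abstract}
The Directed Spanning Forest (DSF) of Baccelli and Bordenave is a tree in $\R^m$ exactly when $m\le 3$, whereas Flammant proved that it is a tree in the hyperbolic space of any dimension. We study the DSF in an arbitrary symmetric space of non-positive curvature and obtain a necessary and sufficient condition which contains both results. The forest is a tree if and only if the \emph{rank} of the space is at most $3$ and the drift of the trajectories lies in the open Weyl chamber. Otherwise it has infinitely many trees. We then locate the drift, and deduce that in every non-flat space of rank $2$ or $3$, for a generic direction, there is a phase transition: the DSF has infinitely many trees at low intensity and only one at high intensity. This happens neither in Euclidean nor in hyperbolic space. We also show that, in both regimes and whatever the rank, bi-infinite branches exist unless the direction belongs to the Euclidean factor. The proofs rest on a packing inequality for the steps of a trajectory.
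\end{abstract}

\section{Introduction}

A random graph built by a local rule often reflects, at large scales, the geometry of the underlying space. The best known contrast is between Euclidean and hyperbolic spaces: for instance, Voronoi percolation acquires a phase with infinitely many unbounded clusters in the hyperbolic plane \cite{BS}. Symmetric spaces of higher rank, in which flat and negatively curved directions coexist, have recently turned out to form a third regime for Poisson--Voronoi models \cite{FMW,GR}. We show that this is also true of directed forests.

The Directed Spanning Forest (DSF) was introduced by Baccelli and Bordenave \cite{BB}. Each point of a homogeneous Poisson point process (PPP) in $\R^m$ is linked to its nearest neighbour among the points having a larger last coordinate. The basic questions are whether all trajectories coalesce, so that the forest is a tree, and whether some branches are bi-infinite. Coupier and Tran \cite{CT} proved that the planar DSF is a tree without bi-infinite branch, and Coupier, Saha, Sarkar and Tran \cite{CSST} identified its scaling limit. Garcia-Sanchez \cite{GS} proved that the DSF is a tree for $m=3$ and has infinitely many trees for $m\ge4$.

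Flammant \cite{F} carried the model over to the real hyperbolic space, replacing the last coordinate by the horodistance to a point at infinity. There the dimension plays no role: the DSF is always a tree, with infinitely many bi-infinite branches. This was the starting point for the study of the hyperbolic Radial Spanning Tree \cite{CFT,RSTT}. In both geometries the answers do not depend on the intensity of the PPP. It is natural to ask which feature of the space decides coalescence, since it is not the dimension, and whether the intensity can ever matter.

\medskip
We answer these questions for the classical family containing both geometries. Let $X$ be a simply connected symmetric space of non-positive curvature and dimension $m\ge2$. Examples are Euclidean and hyperbolic spaces, the spaces $\mathrm{SL}_n(\R)/\mathrm{SO}(n)$, and their products. Let $\xi$ be a point at infinity, and let the \emph{height} $h$ be minus the horodistance (Busemann) function of $\xi$. Given a PPP $\cN$ of intensity $\lambda>0$, the DSF links each $z\in\cN$ to its \emph{parent} $A(z)$, the nearest point of $\cN$ higher than $z$. The \emph{trajectory} from $z_0$ is the sequence $z_{n+1}=A(z_n)$, and a \emph{bi-infinite branch} is such a sequence indexed by $\mathbb Z$.

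We need some vocabulary, detailed in Section \ref{S:settings}. The \emph{rank} $r$ is the dimension of a maximal flat $\fa\simeq\R^r$ of $X$. Horospherical coordinates give a projection $H:X\to\fa$, and $\xi$ is identified with a unit vector of $\fa$ such that $h=\langle H,\xi\rangle$. The positive \emph{roots} are finitely many linear forms $\alpha$ on $\fa$, with $\alpha(\xi)\ge0$, and $\rho$ is half their sum, counted with multiplicities. The open \emph{Weyl chamber} is
\[
\fa^+=\{u\in\fa:\ \alpha(u)>0\text{ for every positive root }\alpha\}.
\]
The direction $\xi$ is \emph{regular} if $\xi\in\fa^+$, and \emph{singular} otherwise. If $X$ is not flat, we say that $\xi$ is \emph{barycentric} when $\xi=\rho/\|\rho\|$. In rank $r\ge2$, a generic direction is regular and not barycentric. Our first result is an exact criterion for coalescence.

\begin{theorem}\label{T:main}
For every $X$, $\xi$ and $\lambda>0$, there is a deterministic vector $v=v(\lambda)\in\fa$, the \emph{drift}, such that a.s.\ $H(z_n)/h(z_n)\to v$ along every trajectory. If
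\[
r\le 3\qquad\text{and}\qquad v\in\fa^+,
\]
then the DSF is a.s.\ a tree. In all other cases it has a.s.\ infinitely many trees.
\end{theorem}

In $\R^m$ there is no root and $r=m$, so we recover the dichotomy of \cite{CT,GS}. In rank one we have $v=\xi\in\fa^+$. This gives the coalescence theorem of \cite{F}, and extends it to the complex, quaternionic and octonionic hyperbolic spaces.

The criterion can be understood as follows. Each root $\alpha$ governs a group of hyperbolic coordinates, in which two trajectories are pulled together if $\alpha(v)>0$. When all these coordinates contract, only the flat ones remain. The difference between two trajectories at the same height then behaves like a centred random walk in dimension $r-1$, which is recurrent exactly when $r\le3$.

In higher rank the drift need not point towards $\xi$. Our second result comes from locating it.

\begin{theorem}\label{T:phase}
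The following statements hold a.s.\\
(i) If $r\ge4$ or if $\xi$ is singular, the DSF has infinitely many trees, whatever $\lambda$.\\
(ii) If $r\le3$ and $\xi$ is regular, the DSF is a tree when $\lambda$ is large enough.\\
(iii) If $X$ is not flat and $\xi$ is not barycentric, the DSF has infinitely many trees when $\lambda$ is small enough.\\
Moreover, the set of intensities for which the DSF is a.s.\ a tree is open.
\end{theorem}

Thus \emph{in every non-flat space of rank $2$ or $3$, for a generic direction, the DSF has a phase transition in the intensity}. For example, for a regular direction and a high intensity, the DSF of $\mathrm{SL}_n(\R)/\mathrm{SO}(n)$ is a tree if and only if $n\le4$. All the behaviours already occur in $\Hy^2\times\R$. Use half-plane coordinates $(x,y)$ and a real coordinate $t$, and let $h=\cos(\phi)\ln y+\sin(\phi)\,t$. For $\phi=0$, the symmetry $t\mapsto-t$ gives $v=\xi$, so the DSF is always a tree. For $\phi=\pi/2$, it always has infinitely many trees. For $0<\phi<\pi/2$ there is a transition. At low intensity the trajectories gain height only through $t$, while $y$ tends to $0$, attracted by the volume that lies near the boundary.

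Our last result deals with bi-infinite branches. Note that $\rho(\xi)=0$ if and only if $\xi$ is a direction of the Euclidean factor of $X$.

\begin{theorem}\label{T:bi}
(i) Suppose that $\rho(\xi)>0$. The DSF has a.s.\ infinitely many bi-infinite branches in each of the following cases: $\lambda$ is large enough; $\lambda$ is small enough; $\xi$ is barycentric; the DSF is a tree.\\
(ii) If $\rho(\xi)=0$, there is a.s.\ no bi-infinite branch, whatever $\lambda$.
\end{theorem}

Part (ii) follows from a classical merging argument (see \cite{CT,RSS} and the discussion in \cite{GS2}), and is included to complete the picture. We do not prove (i) for every intensity, nor that the transition of Theorem \ref{T:phase} occurs at a single point; see Conjecture \ref{C}.

\medskip
The main difficulty with the DSF is its memory: each step reveals an empty region which constrains the following ones. As in \cite{CSST,GS}, we cut the trajectories at renewal times. The constructions in these papers use the shape of balls in a normed space. We use instead a packing inequality, based on the fact that the starting points of the steps longer than $t$ are $t$-separated. This fact is familiar from the nearest neighbour heuristic for the travelling salesman \cite{RSL}. The inequality gives a short construction of the renewal times, uniformly at high intensity. Applied to a well-chosen set, it also controls the drift at low intensity. The scheme that concludes the proof of coalescence (martingale convergence and a local modification) is that of \cite{F}, where bi-infinite branches are also obtained from a second moment bound.

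The paper is organized as follows. Section \ref{S:settings} describes the geometry and the model. Renewal times are constructed in Section \ref{S:renewal}. In Section \ref{S:drift} we study the drift and deduce Theorem \ref{T:phase} from Theorem \ref{T:main}. The two halves of Theorem \ref{T:main} are proved in Sections \ref{S:non} and \ref{S:co}, and Theorem \ref{T:bi} in Section \ref{S:bi}.

\section{Definition of the DSF in a symmetric space and general settings}\label{S:settings}

The letters $c,C$ denote positive constants which may change from line to line. Unless otherwise stated they may depend on $X,\xi,\lambda$ and on the parameter $\kappa$ introduced below, but never on starting points.

\subsection{Symmetric spaces and the horospherical model}

We refer to \cite[Chapter 2]{E} and \cite[Chapters VI and VII]{H} for the following facts. The space $X$ is the product of a Euclidean space and a symmetric space of non-compact type, one of which may be trivial. Fix an origin $o$ and a maximal flat $\fa$ containing the ray from $o$ to $\xi$. Choose the positive roots so that $\alpha(\xi)\ge0$; from now on ``root'' means positive root.

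The Iwasawa decomposition provides a group of isometries $S=Ne^{\fa}$ which fixes $\xi$ and acts simply transitively. We identify $X$ with $S$ and $o$ with the identity. The normal subgroup $N$ is nilpotent and simply connected. Its Lie algebra is an orthogonal sum $\fn=\bigoplus_\alpha\fn_\alpha$, with $[u,Y]=\alpha(u)Y$ for $u\in\fa$ and $Y\in\fn_\alpha$. In the coordinates $z=ne^{H}$, the metric and the volume are
\begin{equation}\label{E:metric}
ds^2=\|dH\|^2+\sum_\alpha e^{-2\alpha(H)}\|(n^{-1}dn)_\alpha\|^2,\qquad d\mu=e^{-2\rho(H)}\,dn\,dH,
\end{equation}
where $2\rho=\sum_\alpha\dim(\fn_\alpha)\,\alpha$. For $N=\R^{m-1}$ and $H=\ln y$, this is the half-space model of $\Hy^m$.

Write $d$ for the distance, $|z|=d(o,z)$, and $B(z,t)$ for open balls, with $B_1=B(o,1)$. The map $z\mapsto H(z)$ is a $1$-Lipschitz homomorphism, $|e^u|=\|u\|$, and the height is $h(z)=\langle H(z),\xi\rangle$. Left translations preserve $d$ and $\mu$, while for right translations
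\begin{equation}\label{E:mod}
\mu(Bg^{-1})=\Delta(g)\mu(B),\qquad \Delta(g):=e^{2\rho(H(g))}.
\end{equation}
Every root is a sum of \emph{simple} roots, and $[\fn,\fn]\perp\fn_\alpha$ when $\alpha$ is simple. For every root $\alpha$, the reflection of $\fa$ in $\ker\alpha$ extends to an isometry of $X$. If $X$ is not flat, we view $\rho$ as a vector and set $\hat\rho=\rho/\|\rho\|$.

Define the upper semi-ball, its volume, and the horizontal deviation by
\[
B_+(z,t)=B(z,t)\cap\{h>h(z)\},\qquad V(t)=\mu(B_+(o,t)),\qquad \dev(z)=d(z,e^{H(z)}).
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{L:geo}
(a) $ct^m\le V(t)\le\mu(B(o,t))\le Ce^{Ct}$, with constants depending only on $m$ and on a lower bound for the curvature.\\
(b) For $\theta>\|\rho\|$, the integral $J(\theta)=\int e^{\rho(H(z))-\theta|z|}\mu(dz)$ is finite.\\
(c) For all $g_0,\dots,g_k\in S$,
\[
\dev(g_0\cdots g_k)\le\sum_{i=0}^k\Theta_{i,k},\qquad\Theta_{i,k}:=\exp\Big(C|g_i|-\min_\alpha\alpha(H(g_{i+1}\cdots g_k))\Big),
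\]
where $\Theta_{i,k}=0$ if $X$ is flat.\\
(d) For each simple root $\alpha$ there is a function $\chi:S\to\R$ such that $|\chi(z)|\le e^{C|z|}$,
\[
\chi(zz')=\chi(z)+e^{\alpha(H(z))}\chi(z'),
\]
and $\mu\{z:|z|\le t,\ |\chi(z)-f(H(z))|\le\eta\}\le C\eta e^{Ct}$ for all $t,\eta>0$ and all measurable $f:\fa\to\R$.
\end{lemma}

\subsection{Exploring the trajectories}

The parent $A(z)$ is a.s.\ well defined for every $z\in\cN$, and also for any deterministic $z\in X$. We shall start trajectories from deterministic points, which are not added to $\cN$. Heights increase along the edges, so the DSF is a forest, and two vertices are in the same tree if and only if their trajectories coalesce. All degrees are a.s.\ finite (see the Appendix).

The horosphere $S_0=\{h=0\}$ is an unbounded subgroup because $m\ge2$, so its action on $\cN$ is mixing. Consequently the number of trees is a.s.\ constant, and a subset of $\cN$ defined in an $S_0$-equivariant way is either a.s.\ empty or a.s.\ infinite.

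For a trajectory $(z_n)$ we set
\[
s_j=d(z_j,z_{j+1}),\qquad U_n=\bigcup_{j<n}B_+(z_j,s_j).
\]
A sequence of Poisson points $z_1,\dots,z_n$ is the beginning of the trajectory from $z_0$ if and only if the heights increase and $\cN\cap U_n=\emptyset$. By the multivariate Mecke formula \cite[Chapter 4]{LP}, $(z_1,\dots,z_n)$ therefore has density
\begin{equation}\label{E:density}
\lambda^ne^{-\lambda\mu(U_n)}\,\mathbf 1\{h(z_0)<\dots<h(z_n),\ z_1,\dots,z_n\notin U_n\}
\end{equation}
with respect to $\mu^{\otimes n}$. Given these points, the rest of $\cN$ is a PPP on $X\setminus U_n$. In particular, \emph{the increments of $\lambda\mu(U_n)$ are i.i.d.\ exponential variables of mean $1$}.

The same formula applies when several trajectories are explored together, each action being chosen according to what has been seen so far. An action consists in revealing the parent of a current endpoint $z$, or in testing whether some $B_+(z,\kappa)$ is empty and revealing the parent if it is not. We shall use the following two consequences.

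\begin{itemize}
\item[(M1)] An outcome with $n$ revealed points and explored empty region $U$ has density $\lambda^ne^{-\lambda\mu(U)}$. Given the outcome, the other points form a PPP on $X\setminus U$.
\item[(M2)] If the closures of the regions explored by the different trajectories are disjoint, this density factorizes. Such outcomes have the same probability as for trajectories running in independent PPPs.
\end{itemize}

\subsection{Two estimates on random walks}

Let $\Sigma_j$ be a sum of $j$ i.i.d.\ vectors of $\R^r$ with a density, a finite second moment and mean $w$. Let $\varphi$ be the centred Gaussian density with the same covariance as one step. Stone's local limit theorem \cite{St} states that, for every ball $B$,
\begin{equation}\label{E:llt}
j^{r/2}\,\PP[\Sigma_j\in x+B]-\mathrm{Leb}(B)\,\varphi\big((x-jw)/\sqrt j\big)\longrightarrow0\quad\text{uniformly in }x.
\end{equation}
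Covering by unit balls, we get, for $t\ge1$,
\begin{equation}\label{E:conc}
\sup_x\PP[\|\Sigma_j-x\|\le t]\le Ct^rj^{-r/2}.
\end{equation}
If the steps are real with mean $w\le0$, then, for $t\ge1$,
\begin{equation}\label{E:ruin}
\PP\big[\min_{i\le j}\Sigma_i\ge-t\big]\le Ct/\sqrt j.
\end{equation}
This is the gambler's ruin estimate \cite[Section 5.1]{LL} when $w=0$, and the case $w<0$ follows by centring the steps.

\section{The renewal decomposition}\label{S:renewal}

\subsection{Renewal times and blocks}

\begin{definition}
Let $\kappa>0$. An index $i\ge0$ is \emph{clear} if $U_i\cap\{h>h(z_i)\}\subset B(z_i,\kappa)$. It is a \emph{renewal time} if it is clear and $B_+(z_i,\kappa)$ contains no point of $\cN$, that is, $s_i\ge\kappa$.
\end{definition}

Let $\tau_0<\tau_1<\cdots$ be the renewal times. For $k\ge1$, the $k$-th \emph{block} is the part of the trajectory between $\tau_{k-1}$ and $\tau_k$. We set
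\[
W_k=z_{\tau_k},\qquad g_k=W_{k-1}^{-1}W_k,\qquad L_k=\kappa+\sum_{\tau_{k-1}\le j<\tau_k}s_j .
\]
The \emph{range} $R_k$ of the block is the closure of the union of its semi-balls $B_+(z_j,s_j)$ and of $B_+(W_k,\kappa)$. It is the region that one explores in order to know the block, and
\begin{equation}\label{E:range}
W_{k-1},W_k\in R_k\subset\overline B(W_{k-1},L_k)\cap\{h\ge h(W_{k-1})\}.
\end{equation}
The event $\{\tau_0=0\}$ has probability $q:=e^{-\lambda V(\kappa)}$. By a \emph{walk started at $z$} we mean the sequence of blocks of the trajectory from $z$, conditioned on this event.

\begin{theorem}\label{T:renewal}
There is $\kappa_0$ such that the following holds for every $\kappa\ge\kappa_0$.\\
(i) There are a.s.\ infinitely many renewal times. The blocks, translated so as to start at $o$, are i.i.d.\ and independent of $(z_0,\dots,z_{\tau_0})$.\\
(ii) $L_1$ and $\tau_1-\tau_0$ have exponential tails, and $g_1$ has a bounded density with respect to $\mu$.\\
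(iii) Let $w=\E[H(g_1)]$ and $v=w/\langle w,\xi\rangle$. Then $H(z_n)/h(z_n)\to v$ a.s. For $z_0=o$ and any $\lambda_0>0$, the convergence in probability is uniform in $\lambda\ge\lambda_0$.
\end{theorem}

By (iii), $v$ does not depend on $\kappa$. With the Mecke formula, (iii) also gives the first assertion of Theorem \ref{T:main}. By (ii), $H(g_1)$ has a density, so that \eqref{E:llt}--\eqref{E:ruin} are available.

\subsection{The packing inequality}

\begin{lemma}\label{L:pack}
Let $Q\subset B_+(o,t)$ be such that $|xy^{-1}|<t$ for all $x,y\in Q$. Then
\[
\#\{j<n:\ s_j\ge t\}\ \mu(Q)\le\mu(U_n).
\]
\end{lemma}

\begin{proof}
If $s_j\ge t$, then $z_jQ\subset U_n$. If $i<j$, then $z_j$ is a Poisson point higher than $z_i$, so $d(z_i,z_j)\ge s_i$. On the other hand, $z_ix=z_jy$ with $x,y\in Q$ implies $d(z_i,z_j)=|xy^{-1}|<t$. Hence the sets $z_jQ$ with $s_j\ge t$ are disjoint.
\end{proof}

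Take $Q=B_+(o,t/2)$, use Lemma \ref{L:geo}(a) and integrate over $t\ge\ell$. Since $m\ge2$, we obtain
\begin{equation}\label{E:long}
\sum_{j<n}s_j\mathbf 1_{s_j\ge\ell}\le C\mu(U_n)/\ell\qquad(\ell\ge1).
\end{equation}

\subsection{Proof of Theorem \ref{T:renewal}}

Let $\lambda\ge\lambda_0$. Multiplying distances by $\lambda^{1/m}$ does not change the forest and makes the intensity equal to $1$. The curvature and $\|\rho\|$ remain bounded, uniformly in $\lambda\ge\lambda_0$. We work in these units, and \emph{all constants in this proof are uniform in $\lambda\ge\lambda_0$}. Let $z_0=o$ and $h_j=h(z_j)$.

\paragraph{Step 1: the height grows linearly.}
Outside an event of probability $e^{-cn}$ we have $\mu(U_n)\le2n$, and then $\sum_{j<n}s_j\le C_1n$ by \eqref{E:long}.

Fix $a$ such that $\int e^{-a|z|}d\mu\le C$. For integers $0\le j\le1/\delta$, the maps $z\mapsto ze^{j\delta\xi}$ send the slab $\{0<h<\delta\}$ onto disjoint slabs. They move each point by at most $1$ and multiply volumes by at least $e^{-2\|\rho\|}$. Hence the integral of $e^{-a|z|}$ over this slab is at most $C\delta$. We can thus choose $a'$ so large that
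\[
\int_{\{h>0\}}e^{-a|z|-a'h(z)}\mu(dz)\le e^{-aC_1-2}.
\]
Dropping the exponential factor in \eqref{E:density} gives $\E[\exp(-a\sum_{j<n}s_j-a'h_n)]\le e^{-(aC_1+2)n}$. By Markov's inequality, $\PP[\sum_{j<n}s_j\le C_1n,\ h_n\le n/a']\le e^{-n}$. So the event
\[
G_n=\{\mu(U_n)\le2n,\ h_n\ge n/a'\}
\]
satisfies $\PP[G_n^c]\le 2e^{-cn}$.

\paragraph{Step 2: on $G_n$, many indices are clear.}
Let $\ell,K\ge1$, and consider the windows $[2k\ell,(2k+2)\ell)$ contained in $[0,n/a']$. Call a window \emph{good} if it contains at most $K$ of the heights $h_0,\dots,h_{n-1}$, and meets no interval $[h_j,h_j+s_j]$ with $j<n$ and $s_j\ge\ell$. Such an interval meets at most $3s_j/\ell$ windows. By \eqref{E:long}, on $G_n$ the number of good windows is at least
\[
\frac{n}{2a'\ell}-1-\frac{Cn}{\ell^2}-\frac nK .
\]
We fix $\ell$ and then $K$ so that this is at least $cn$ for $n$ large, and we set $\kappa_0=(K+1)\ell$.

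Take a good window, and let $i$ be the first index with $h_i\ge(2k+1)\ell$. Then $1\le i\le n$. Suppose that $j<i$ and $h_j+s_j\ge h_i$. The interval $[h_j,h_j+s_j]$ contains the middle of the window, so $s_j<\ell$ and $h_j,\dots,h_i$ all lie in the window. Thus $i-j\le K$, and the steps between $j$ and $i$ are shorter than $\ell$. This gives $B(z_j,s_j)\subset B(z_i,\kappa_0)$. The other semi-balls of $U_i$ do not reach the height $h_i$, so $i$ is clear. The case $j=i-1$ shows that $h_i$ lies in the window, so distinct good windows give distinct clear indices.

\paragraph{Step 3: conclusion.}
Whether $i$ is clear depends only on $z_0,\dots,z_i$. Given these points, $s_i\ge\kappa$ with probability at least $q$. The first positive renewal time $\tau$ therefore satisfies
\[
\PP[\tau>n]\le\PP[G_n^c]+(1-q)^{cn}
\]
for large $n$. By Step 1, $\sum_{j<\tau}s_j$ also has an exponential tail. Conditioning on $\{\tau_0=0\}$ multiplies these bounds by at most $1/q$.

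Given $z_0,\dots,z_i$ and the fact that $i$ is a renewal time, the process above $z_i$ is a PPP outside $B_+(z_i,\kappa)$, by (M1). Moreover $U_i\cap\{h>h_i\}\subset B_+(z_i,s_i)$, so the later renewal times are those of the trajectory started at $z_i$. This proves (i) and the tail bounds in (ii). For a walk started at $o$, $g_1$ is a Poisson point, so $\PP[g_1\in B]\le\mu(B)/q$.

The a.s.\ convergence in (iii) is the law of large numbers. By Step 1, $\langle w,\xi\rangle\ge\E[\tau_1-\tau_0]/a'\ge1/a'$. With $\kappa=\kappa_0$ all our tail bounds are uniform, so Kolmogorov's maximal inequality makes the convergence in probability uniform in $\lambda\ge\lambda_0$. \qed

\section{Controlling the drift of trajectories}\label{S:drift}

Since $\fa^+$ is open, and $\rho>0$ on $\fa^+$ when $X$ is not flat, Theorem \ref{T:phase} follows from Theorem \ref{T:main} and the next proposition.

\begin{proposition}\label{P:drift}
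(i) If $\xi$ is singular, then $v\notin\fa^+$.\\
(ii) The map $\lambda\mapsto v(\lambda)$ is continuous, and $v(\lambda)\to\xi$ as $\lambda\to\infty$.\\
(iii) If $X$ is not flat and $\xi\neq\hat\rho$, then $\rho(v(\lambda))<0$ for $\lambda$ small enough.
\end{proposition}

\subsection{Proof of (i): singular directions}

Suppose that $v\in\fa^+$, so that $\alpha(w)>0$ for every root. Apply Lemma \ref{L:geo}(c) to the increments of a walk started at a deterministic point $g_0$. By Theorem \ref{T:renewal}(ii) and Chernoff's bound,
\begin{equation}\label{E:theta}
\PP\big[\Theta_{i,k}>e^{-c(k-i)}\big]\le Ce^{-c(k-i)}
\end{equation}
for $1\le i\le k$, and also for $i=0$ if $|g_0|\le ck$. For $i\ge1$ the law of $\Theta_{i,k}$ depends only on $k-i$. Hence
\begin{equation}\label{E:tightsum}
\text{the sequence }\Big(\sum_{i=1}^k\Theta_{i,k}\Big)_{k\ge1}\text{ is tight.}
\end{equation}
For the walk started at $o$, it follows that $d(W_k,e^{kw})/k\to0$ in probability.

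Suppose also that $\alpha(\xi)=0$ for some root. The reflection $\sigma$ in $\ker\alpha$ extends to an isometry fixing $o$ and $\xi$. This isometry preserves $d$ and $h$, hence the law of $W_k$. So $d(W_k,e^{k\sigma w})/k\to0$ in probability as well. This forces $\sigma w=w$, contradicting $\alpha(w)>0$. \qed

\subsection{Proof of (ii): high intensity}

For fixed $n$, the law of $H(z_n)/h(z_n)$ is continuous in $\lambda$ by \eqref{E:density}. The uniformity in Theorem \ref{T:renewal}(iii) then shows that $v$ is continuous.

Let $\varepsilon=\lambda^{-1/m}$, and use the coordinates $(Y,u)\in\fn\oplus\fa\mapsto\exp(\varepsilon Y)e^{\varepsilon u}$. As $\lambda\to\infty$, by \eqref{E:metric}, the distance $d/\varepsilon$ converges locally uniformly to the Euclidean distance of $\fn\oplus\fa$. On each compact set, $\cN$ converges in total variation to a PPP of unit intensity. The map $H/\varepsilon$ is the orthogonal projection onto $\fa$. Since there are a.s.\ no ties in the limit, the first $n$ steps converge in law to those of the Euclidean DSF of direction $\xi$.

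Theorem \ref{T:renewal} applies to the Euclidean DSF, whose drift is $\xi$ by symmetry about the axis $\R\xi$. Using the uniformity once more, and letting first $\lambda$ and then $n$ tend to infinity, we get $v(\lambda)\to\xi$. \qed

\subsection{Proof of (iii): low intensity}

Here the constants do not depend on $\lambda$. Let $\gamma=\langle\xi,\hat\rho\rangle\in[0,1)$ and
\[
\beta=\frac{2\|\rho\|}{1+\gamma}>\|\rho\|.
\]
We show that the average step is not much longer than $\beta^{-1}\ln(1/\lambda)$, and that such steps are too short to prevent $\rho(H)$ from decreasing.

\paragraph{Step 1: the steps are short.}
For $t$ large, let $b=(t-2)/(1+\gamma)$, $a=\gamma b+1$ and
\[
Q=e^{a\xi}\,B_1\,e^{-b\hat\rho}.
\]
For $x,y\in Q$ we have $h(x)>a-1-\gamma b=0$ and $|x|<a+1+b=t$. Also $|xy^{-1}|<2a+2$, which is less than $t$ for large $t$ because $2\gamma<1+\gamma$. By \eqref{E:mod}, $\mu(Q)=\mu(B_1)e^{2\|\rho\|b}\ge ce^{\beta t}$. Lemma \ref{L:pack} gives
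\[
\#\{j<n:s_j\ge t\}\le Ce^{-\beta t}\mu(U_n).
\]
Integrate this over $t\ge\beta^{-1}\ln(1/\lambda)$, for $\lambda$ small. As $\lambda\mu(U_n)/n\to1$, we obtain a.s.
\begin{equation}\label{E:short}
\limsup_n\frac1n\sum_{j<n}s_j\le\beta^{-1}\ln(1/\lambda)+C.
\end{equation}

\paragraph{Step 2: short steps lose volume.}
Fix $\theta\in(\|\rho\|,\beta)$ and let $z_0=o$. By \eqref{E:density} and Lemma \ref{L:geo}(b),
\[
\E\Big[\exp\Big(\rho(H(z_n))-\theta\sum_{j<n}s_j\Big)\Big]\le(\lambda J(\theta))^n.
\]
By Markov's inequality, the Borel--Cantelli lemma and \eqref{E:short}, a.s.
\[
\limsup_n\frac1n\rho(H(z_n))\le-\Big(1-\frac\theta\beta\Big)\ln(1/\lambda)+C.
\]
The left-hand side equals $\rho(w)/\E[\tau_1-\tau_0]$, and the right-hand side is negative for small $\lambda$. \qed

\section{Proof of non-coalescence}\label{S:non}

In this section we assume that $r\ge4$ or $v\notin\fa^+$, and we show that there are infinitely many trees. For independent walks $W,W'$ started at $z,z'\in S_0$, let
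\[
p_{k,k'}(z,z')=\PP\big[d(W_k,W'_{k'})\le L_{k+1}+L'_{k'+1}\big].
\]
By \eqref{E:range}, this bounds the probability that $R_{k+1}$ meets $R'_{k'+1}$.

\begin{lemma}\label{L:sum}
We have $\sum_{k,k'\ge0}\ \sup_{z,z'\in S_0}p_{k,k'}(z,z')<\infty$.
\end{lemma}

Let us admit the lemma. Each $p_{k,k'}(z,z')$ tends to $0$ as $d(z,z')\to\infty$, hence so does their sum, by dominated convergence. For any integer $M$ we can thus find $M$ points of $S_0$ such that, with probability at least $1/2$, independent walks started at these points have pairwise disjoint ranges. Apply (M2) to the first $k$ blocks and let $k\to\infty$. The $M$ trajectories of the DSF are disjoint with probability at least $q^M/2$. The number of trees is a.s.\ constant, so it is infinite.

\begin{proof}[Proof of Lemma \ref{L:sum}]
Let $n=k+k'$ be large and $t=(\ln n)^2$. Call an event \emph{negligible} if its probability is $O(n^{-3})$, uniformly in $z,z',k,k'$. Such events contribute a finite amount to the sum. Outside a negligible event, $L_i,L_i'\le t$ for all $i\le n+1$. It is therefore enough to bound the probability of
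\[
E=\{d(W_k,W'_{k'})\le2t\}.
\]
If $|k-k'|>n^{2/3}$, then $h(W_k)-h(W'_{k'})$ has mean at least $cn^{2/3}$ in absolute value, and $E$ is negligible by Bernstein's inequality. For each $n$ there remain $O(n^{2/3})$ pairs, for which $k,k'\ge n/3$. It suffices to prove that, for these pairs,
\begin{equation}\label{E:goal}
\PP[E]\le n^{-2+o(1)}.
\end{equation}
On $E$ we have $\|H(W_k)-H(W'_{k'})\|\le2t$. If $r\ge4$, \eqref{E:goal} follows from \eqref{E:conc}.

Otherwise $\alpha(w)\le0$ for some simple root $\alpha$, and $r\ge2$, since $v=\xi\in\fa^+$ in rank one. Let $a_j=\alpha(H(W_j))$ and
\[
F=\{a_j\le a_k+t^2\text{ for all }j\le k\}.
\]
We claim that $E\setminus F$ is negligible. Let $\chi$ be given by Lemma \ref{L:geo}(d). On $E\cap\{a_j>a_k+t^2\}$,
\[
|\chi(W_k)-\chi(W'_{k'})|=e^{a_k}|\chi(W_k^{-1}W'_{k'})|\le e^{a_j}\eta,\qquad\eta:=e^{Ct-t^2}.
\]
On the other hand,
\[
\chi(W_k)=\chi(W_j)+e^{a_j}\Big(\chi(g_{j+1})+e^{\alpha(H(g_{j+1}))}\chi(g_{j+2}\cdots g_k)\Big).
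\]
So $|\chi(g_{j+1})-f(H(g_{j+1}))|\le\eta$, for a function $f$ determined by the other increments of the two walks. Recall that $g_{j+1}$ has a bounded density. By Lemma \ref{L:geo}(d), this happens together with $|g_{j+1}|\le t$ with probability at most $Ce^{Ct-t^2}$. A union bound over $j<k$ proves the claim. The same holds for the analogous event $F'$ of the second walk.

On $F$ we have $a_k-a_{k-i}\ge-t^2$ for all $i\le k/2$. This condition involves only the last $\lfloor k/2\rfloor$ increments of $W$, and has probability at most $Ct^2/\sqrt n$ by \eqref{E:ruin}. The event $F'$ is independent of $W$ and obeys the same bound. Given $W'$ and these last increments, we apply \eqref{E:conc} to the remaining increments of $W$. Thus
\[
\PP[E\cap F\cap F']\le C\,(t^2n^{-1/2})^2\,t^rn^{-r/2},
\]
which gives \eqref{E:goal} because $r\ge2$.
\end{proof}

\section{Proof of coalescence}\label{S:co}

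In this section $r\le3$ and $v\in\fa^+$. We fix two deterministic points and prove that the event $\CO$ that their trajectories coalesce has probability $1$. This is enough, by the Mecke formula. Indeed, adding the two points to $\cN$ can only change the lower trajectory, by making it pass through the higher point.

\subsection{Notation and heart of the proof}

Let $t$ exceed both starting heights. Explore each trajectory up to its first vertex of height larger than $t$. Call these vertices $\hat z,\hat z'$, the explored regions $\hat U,\hat U'$, and the generated $\sigma$-algebra $\mathcal F_t$. Let $\Tight(t,\kappa)$ be the event that
\[
h(\hat z),h(\hat z')\le t+\kappa,\qquad\hat U\cap\{h>t\}\subset B(\hat z,\kappa),\qquad\hat U'\cap\{h>t\}\subset B(\hat z',\kappa).
\]

We also run two walks $W,W'$ together, by adding at each time one block to the walk whose endpoint is lower (to $W$ in case of a tie). At time $n$ the endpoints are $W_{k_n}$ and $W'_{k_n'}$, with $k_n+k'_n=n$. We denote their distance by $D_n$. The proof rests on three lemmas.

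\begin{lemma}\label{L:tight}
$\lim_{\kappa\to\infty}\liminf_{t\to\infty}\PP[\Tight(t,\kappa)]=1$.
\end{lemma}

\begin{lemma}\label{L:approach}
For $\kappa\ge\kappa_0$ there is $D\ge2\kappa$ with the following property. Start independent walks at points $z,z'$ such that $d(z,z')>D$ and $|h(z)-h(z')|\le\kappa$. Let $T=\min\{n:D_n\le D\}$, and let $R,R'$ be the unions of the ranges of the first $k_T$ blocks of $W$ and of the first $k'_T$ blocks of $W'$. With probability at least $1/2$, $T$ is finite and:\\
(a) the sets $R\cap R'$, $R\cap\overline B(z',\kappa)$ and $R'\cap\overline B(z,\kappa)$ are empty;\\
(b) $R\cup R'\subset\{h\le h_*+D\}$, where $h_*$ is the height of the lower endpoint at time $T$.
\end{lemma}

\begin{lemma}\label{L:force}
Suppose that the two trajectories have been explored up to endpoints $y,y'$ with $d(y,y')\le D$ and $h(y)\le h(y')$, and that the explored region lies in $\{h\le h(y)+D\}$. Then the conditional probability of $\CO$ is at least a constant $c_D>0$.
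\end{lemma}

We first deduce coalescence. Fix $\kappa\ge\kappa_0$ and the corresponding $D$. We claim that
\begin{equation}\label{E:lower}
\PP[\CO\mid\mathcal F_t]\ge q^2c_D/2\qquad\text{on }\Tight(t,\kappa).
\end{equation}
On this event the explored region lies below the height $t+2\kappa\le t+D$. If $d(\hat z,\hat z')\le D$, Lemma \ref{L:force} applies directly.

Otherwise, with conditional probability at least $q^2$, both $B_+(\hat z,\kappa)$ and $B_+(\hat z',\kappa)$ are empty. Condition on this, and explore the trajectories from $\hat z$ and $\hat z'$ block by block, up to the time $T$. For an outcome satisfying (a), the newly explored region is, up to a null set, the disjoint union of $R\setminus B_+(\hat z,\kappa)$ and $R'\setminus B_+(\hat z',\kappa)$. By (M1), this outcome has the same conditional density as for independent walks. So (a) and (b) hold with conditional probability at least $1/2$, and then Lemma \ref{L:force} applies. This proves \eqref{E:lower}.

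By martingale convergence, $\PP[\CO\mid\mathcal F_t]\to0$ a.s.\ on $\CO^c$ as $t\to\infty$ along the integers. With \eqref{E:lower}, this gives $\PP[\CO^c\cap\Tight(t,\kappa)]\to0$. Lemma \ref{L:tight} then yields $\PP[\CO^c]=0$, which completes the proof of Theorem \ref{T:main}.

\subsection{Proof of Lemma \ref{L:tight}}

We first confine a walk to a cone. Fix $b\ge1$ such that $b\,\E[h(g_1)]>\E[L_1]$, and set
\[
\Gamma_k=\sup_{j\ge k}\Big(L_{k+1}+\dots+L_{j+1}-b\big(h(W_j)-h(W_k)\big)\Big).
\]
Then $\Gamma_k\ge L_{k+1}$. This variable is independent of the trajectory up to $W_k$, and $\PP[\Gamma_k\ge x]\le Ce^{-cx}$ by Chernoff's bound. By \eqref{E:range}, for $j\ge k$ and $u\in R_{j+1}$,
\begin{equation}\label{E:cone}
d(W_k,u)\le\Gamma_k+b\big(h(W_j)-h(W_k)\big)\le\Gamma_k+b\big(h(u)-h(W_k)\big).
\end{equation}

It is enough to treat one trajectory, which we cut into blocks with the parameter $\kappa_0$. With probability tending to $1$ as $t\to\infty$, the region explored before $\tau_0$ lies below the height $t$. In this case, let $k$ be the first index such that $R_{k+1}$ meets $\{h>t\}$. Then $0\le t-h(W_k)\le\Gamma_k$. The point $\hat z$ and the set $\hat U\cap\{h>t\}$ lie in ranges $R_{j+1}$ with $j\ge k$ and $h(W_j)\le t$. By \eqref{E:cone}, they are within distance $(1+b)\Gamma_k$ of $W_k$. The required conditions therefore hold if $\Gamma_k<\kappa/(2+2b)$.

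The heights $h(W_k)$ form a renewal process, so the mean number of them in any unit interval is at most a constant. Splitting according to the integer part $i$ of $t-h(W_k)$, we bound the probability of failure by
\[
o(1)+C\sum_{i\ge0}\PP\big[\Gamma_0\ge\max(i,\kappa/(2+2b))\big].
\]
Here $b$, $C$ and $\Gamma_0$ do not depend on $\kappa$, so the sum tends to $0$ as $\kappa\to\infty$. \qed

\subsection{Proof of Lemma \ref{L:approach}}

The relative position $W_{k_n}^{-1}W'_{k'_n}$ is a Markov chain on $S$. Write $\PP_y$ for the law of the walks started at $o$ and $y$.

\paragraph{Step 1: a lower bound.}
We show that there is $D_*$ such that
\begin{equation}\label{E:low}
\PP_y[D_n\le D_*]\ge cn^{(1-r)/2}\qquad\text{for }n\ge C(1+|y|^2).
\end{equation}
Choose $\delta\in(0,1)$ and $M$ large such that $\PP[h(g_1)>\delta,\ |g_1|\le M]>0$. Let $k+k'=n-2$ with $|k-k'|\le\sqrt n$, and let $j=\lfloor n^{1/3}\rfloor$. Consider the sums that bound $\dev(W_k)$ and $\dev(W'_{k'})$ in Lemma \ref{L:geo}(c).

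If $M$ and $n$ are large, then by \eqref{E:tightsum} the following holds with probability at least $1/2$: for both walks, the last $j$ terms of the sum add up to at most $M-1$, and the last $j$ increments have total length at most $\sqrt n$. This event involves only the last $j$ increments of each walk. Condition on them. Since $\|H(y)\|$ and $|k-k'|$ are at most $\sqrt n$, the central limit theorem for $W'$ and \eqref{E:llt} for $W$ show that $\|H(W_k)-H(W'_{k'})\|<\delta$ with conditional probability at least $cn^{-r/2}$. Finally, by \eqref{E:theta}, the other terms of each sum add up to at most $1$, outside an event of probability $Ce^{-cj}=o(n^{-r/2})$. Hence
\[
\PP_y\big[\|H(W_k)-H(W'_{k'})\|<\delta,\ d(W_k,W'_{k'})\le2M+1\big]\ge cn^{-r/2}.
\]
At the cost of a constant factor, we also require that the next increment of each walk has height larger than $\delta$ and length at most $M$. Then the $n$ points $W_0,\dots,W_k,W'_0,\dots,W'_{k'}$ are lower than both $W_{k+1}$ and $W'_{k'+1}$. This means that $(k_n,k'_n)=(k+1,k'+1)$, and so $D_n\le D_*:=4M+1$. These events are disjoint for different $k$. Summing over the order of $\sqrt n$ values of $k$ gives \eqref{E:low}.

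\paragraph{Step 2: an upper bound.}
We show that, for all $y$ and all $n\ge1$,
\begin{equation}\label{E:up}
\PP_y[D_n\le D_*]\le Cn^{(1-r)/2}.
\end{equation}
If $D_n\le D_*$, then $\|H(W'_{n-k})-H(W_k)\|\le D_*$ for some $0\le k\le n$. This vector is the sum of $x_k=H(y)+(n-2k)w$ and of $n$ independent centred terms, which we split into two halves. By \eqref{E:conc}, each half lies in a given ball of radius $D_*$ with probability at most $Cn^{-r/2}$. If $\|x_k\|\ge2D_*$, one of the halves must also have norm at least $\|x_k\|/4$. Applying Chebyshev's inequality to that half and \eqref{E:conc} to the other, we get the bound $Cn^{-r/2}\min(1,n/\|x_k\|^2)$. Since $w\ne0$, summing over $k$ gives \eqref{E:up}.

\paragraph{Step 3: recurrence.}
Let $T_*=\min\{n:D_n\le D_*\}$. By the Markov property and \eqref{E:up},
\[
\sum_{i\le n}\PP_y[D_i\le D_*]\le\PP_y[T_*<\infty]\Big(1+C\sum_{i=1}^ni^{(1-r)/2}\Big).
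\]
The last sum diverges because $r\le3$. So \eqref{E:low} gives $\PP_y[T_*<\infty]\ge c$ for every $y$, and L\'evy's zero-one law implies that $T_*<\infty$ a.s.

Moreover, let $x\ge1$. By \eqref{E:low}, from any time at which $D_n\le x$, the distance drops to $D_*$ or less within $Cx^2$ further moves with probability at least $cx^{-2}$. Hence, for every $y$,
\begin{equation}\label{E:green}
\E_y\big[\#\{n<T_*:D_n\le x\}\big]\le Cx^4.
\end{equation}

\paragraph{Step 4: the walks approach without touching.}
Let $\varepsilon=1/(8b)$, where $b$ and $\Gamma_k$ are now defined with the parameter $\kappa$. Call the time $n$ \emph{calm} if $\Gamma_{k_n}$ and $\Gamma'_{k'_n}$ are both at most $\varepsilon D_n$. These two variables depend only on the blocks not yet added. For an integer $D\ge D_*$, by \eqref{E:green}, the probability that some $n<T$ is not calm is at most
\[
\sum_{x\ge D}C(x+1)^4e^{-c\varepsilon x}.
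\]
Choose $D\ge\max(D_*,6b\kappa)$ so that this is at most $1/2$. We assume that every $n<T$ is calm, and check (a) and (b).

Consider the block added just after a time $n<T$. By symmetry we may suppose that it starts at $W_k$, with $k=k_n$ and $h(W_k)\le h(W'_{k'_n})$. Let $u\in R_{k+1}$, so that $d(W_k,u)\le\varepsilon D_n$. If $u$ also belonged to the range of a block of $W'$ added later, \eqref{E:cone} would give $d(W'_{k'_n},u)\le(1+b)\varepsilon D_n$. Then $D_n\le3b\varepsilon D_n$, which is impossible. So $R\cap R'=\emptyset$.

If $u\in R\cap\overline B(z',\kappa)$, then $h(u)\le h(z)+2\kappa$. By \eqref{E:cone} at time $0$, we get $d(z,z')\le\varepsilon d(z,z')+2b\kappa+\kappa$, contradicting $d(z,z')>6b\kappa$. The set $R'\cap\overline B(z,\kappa)$ is treated in the same way, and (a) is proved.

For (b), suppose that the above range $R_{k+1}$ rises above $h_*$, so that $h(W_k)\le h_*<h(W_k)+\varepsilon D_n$. Both endpoints at time $T$ have height at most $h_*+D$. By \eqref{E:cone}, each of them is within distance
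\[
\varepsilon D_n+b(\varepsilon D_n+D)\le D_n/4+bD
\]
of the endpoint of the same walk at time $n$. Hence $D_n\le D+D_n/2+2bD$, so $D_n\le6bD$ and $\varepsilon D_n\le D$. Thus $R_{k+1}$ lies below the height $h_*+D$. \qed

\subsection{Proof of Lemma \ref{L:force}}

The ball $B^{up}=B(ye^{(D+1)\xi},1)$ lies in $\{h>h(y)+D\}$. It is therefore unexplored, and higher than $y$ and $y'$. By (M1), with conditional probability at least
\[
c_D=\lambda\mu(B_1)\exp\big(-\lambda\mu(B(o,3D+2))\big),
\]
the ball $B(y,3D+2)$ contains exactly one new point $u$, and $u\in B^{up}$. Since $d(y,u)$ and $d(y',u)$ are less than $2D+2$, the parents of $y$ and $y'$ lie in $B(y,3D+2)$. No previously revealed point is higher than $y'$, so $A(y')=u$. The parent of $y$ is either $u$ or a revealed point higher than $y$, which must belong to the second trajectory. In both cases the trajectories coalesce. \qed

\section{The bi-infinite branches}\label{S:bi}

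\subsection{A criterion and sketch of the proof}

By \eqref{E:mod}, the quantity $\E[\Delta(g_1)]\in(0,\infty]$ is the mean number of blocks that end at a typical renewal point. It plays the role of the mean offspring in a Galton--Watson tree.

\begin{proposition}\label{P:crit}
If $\E[\Delta(g_1)]>1$ for some $\kappa\ge\kappa_0$, there are a.s.\ infinitely many bi-infinite branches.
\end{proposition}

Suppose that $\rho(\xi)>0$. By Jensen's inequality, the criterion holds whenever $\rho(v)>0$. This is so for large $\lambda$ by Proposition \ref{P:drift}(ii), and when the DSF is a tree by Theorem \ref{T:main}. It is also so when $\xi=\hat\rho$, because then $\rho(v)=\|\rho\|\langle v,\xi\rangle=\|\rho\|$. We prove the proposition in Step 1, treat small intensities in Step 2, and prove Theorem \ref{T:bi}(ii) in Step 3.

\subsection{Step 1: proof of Proposition \ref{P:crit}}

Call the $k$-th block \emph{admissible} if $L_k\le K$ and $h(g_k)\ge1/K$. We choose $K$ so large that
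\[
M:=\E[\Delta(g_1);\ \text{the first block is admissible}]\in(1,\infty).
\]
Let $E_k(x,B)$ be the event that, for the trajectory from $x$, we have $\tau_0=0$, the first $k$ blocks are admissible, and $W_k\in B$. By Fubini's theorem and \eqref{E:mod},
\begin{equation}\label{E:mt}
\int\PP[E_k(x,B)]\,\mu(dx)=qM^k\mu(B).
\end{equation}
Let $Z_n$ be the number of $x\in\cN$ for which $E_n(x,B_1)$ occurs. Then $\E[Z_n]=\lambda q\mu(B_1)M^n$. A point has no influence on the trajectory from a higher point, so the Mecke formula gives
\[
\E[Z_n^2]=\E[Z_n]+2\lambda^2\iint_{h(x')<h(x)}\PP\big[E_n(x,B_1)\cap E_n(x',B_1)\text{ occurs for }\cN\cup\{x\}\big]\mu(dx')\mu(dx).
\]

Fix $x$ and condition on its first $n$ blocks, on the event $E_n(x,B_1)$. Let $R$ be the union of their ranges and of $\overline{B_1}$. By (M1), under this conditioning we can construct a PPP $\cN'$ on $X$ which agrees with $\cN\cup\{x\}$ outside $R$.

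Suppose that $E_n(x',B_1)$ occurs, and let $k<n$ be the first index such that $R'_{k+1}$ meets $R$. Then $W'_k$ is within distance $2K+2$ of some $W_i$ with $0\le i\le n$. Admissibility gives
\[
h(W'_k)\ge-1-K(n-k),\qquad h(W_i)\le1-(n-i)/K,
\]
and so $n-i\le C(n-k)$. Thus $W'_k$ belongs to a set $\Lambda_k$, determined by the first trajectory, with $\mu(\Lambda_k)\le C(n-k)$. The first $k$ blocks from $x'$ avoid $R$, so they are the same for $\cN'$. Hence either $k=0$ and $x'\in\Lambda_0$, or $E_k(x',\Lambda_k)$ occurs for $\cN'$. By \eqref{E:mt}, the integral over $x'$ of the conditional probability is at most
\[
\sum_{k<n}C(n-k)M^k\le CM^n.
\]
We conclude that $\E[Z_n^2]\le CM^{2n}$, and $\PP[Z_n>0]\ge c$ by the Cauchy--Schwarz inequality.

With positive probability, $Z_n>0$ for infinitely many $n$. Some point of $\cN\cap B_1$ then has arbitrarily long lines of descendants. Since degrees are finite, it lies on a bi-infinite branch, by K\"onig's lemma. Now consider the set of vertices which are the last one in $\{h\le1\}$ on some bi-infinite branch. It is $S_0$-equivariant and non-empty with positive probability, hence a.s.\ infinite. Distinct vertices of this set belong to distinct branches. \qed

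\subsection{Step 2: low intensity}

Let $\gamma=\langle\xi,\hat\rho\rangle>0$. On $B_+(o,t)$ we have $\rho(H)\ge-\|\rho\|\sqrt{1-\gamma^2}\,t$. Lemma \ref{L:geo}(b), with $\theta$ close to $\|\rho\|$, gives
\[
V(t)\le J(\theta)\exp\big((\theta+\|\rho\|\sqrt{1-\gamma^2})\,t\big)=o(e^{2\|\rho\|t}).
\]
Define $t$ by $\lambda V(t+1)=1$, so that $t\to\infty$ as $\lambda\to0$. Let $Q_t=e^{t\hat\rho}B_1$. The integral of $\Delta$ over $Q_t$ is a constant times $e^{2\|\rho\|t}$. Hence, for $\lambda$ small,
\[
e^{-1}\lambda\int_{Q_t}\Delta\,d\mu\ge2\qquad\text{and}\qquad\gamma t\ge4 .
\]
Fix such a $\lambda$ and take $\kappa\ge\max(\kappa_0,(t+2)^2)$.

Consider the sequences $o=z_0,z_1,\dots,z_{n+1}$ with $z_1\in Q_{\kappa+1}$ and $z_j^{-1}z_{j+1}\in Q_t$ for $j\ge1$. We have $\kappa<s_0<\kappa+2$, and $s_j<t+1$ for $j\ge1$. Each step raises $h$ by at least $1$, and raises $\langle H,\hat\rho\rangle$ by at least $\max(3,s_j-2)$. So $d(z_i,z_j)>s_i$ for $j\ge i+2$, and the indicator in \eqref{E:density} equals $1$. The density of such a sequence is therefore at least $c(\lambda/e)^n$.

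Let $n\ge\kappa+2$. Only steps $j\ge1$ with $n+1-j\le t+1$ have semi-balls reaching above $z_{n+1}$, so the index $n+1$ is clear. It is a renewal time with conditional probability at least $q$. For the walk started at $o$ and $\varepsilon>0$, we obtain
\[
\sum_{k\ge1}\E\big[\Delta(g_1)e^{-\varepsilon h(g_1)}\big]^k=\E\Big[\sum_{k\ge1}\Delta(W_k)e^{-\varepsilon h(W_k)}\Big]\ge c\,2^ne^{-\varepsilon(t+1)n},
\]
with $c$ independent of $n$. For small $\varepsilon$ the right-hand side is unbounded. Hence $\E[\Delta(g_1)e^{-\varepsilon h(g_1)}]\ge1$, and $\E[\Delta(g_1)]>1$. This completes the proof of Theorem \ref{T:bi}(i). \qed

\subsection{Step 3: proof of (ii)}

If $\rho(\xi)=0$, the direction $\xi$ is fixed by the translations of the Euclidean factor and by the connected isometry group of the other factor. Their product is transitive and unimodular. The Mass Transport Principle \cite{BS} then holds: for an equivariant transport between Poisson points, the mean mass leaving $B_1$ equals the mean mass entering it.

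Let $\mathcal B$ be the set of vertices lying on bi-infinite branches, and let each of them send a unit mass to its parent. Every vertex of $\mathcal B$ sends one unit and receives at least one. So a.s.\ it has exactly one child in $\mathcal B$, and distinct bi-infinite branches are disjoint.

Suppose that $\mathcal B\neq\emptyset$ with positive probability. As at the end of Step 1, infinitely many bi-infinite branches then cross $S_0$. So for some $K$, with positive probability, two of them have their first vertices of positive height, $y$ and $y'$, in $B(o,K)$. Delete all the other points of $B(o,3K+2)\cap\{h>0\}$, and add a uniform point $u$ of $B(e^{(K+1)\xi},1)$. The law of the new configuration is absolutely continuous with respect to that of $\cN$, by insertion and deletion tolerance \cite{HS}.

In the new configuration the trajectories from $y$ and $y'$ pass through $u$. Each earlier vertex of the two branches either keeps its parent or becomes one of the finitely many children of $u$. Thus two distinct bi-infinite branches pass through $u$, a contradiction. \qed

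\medskip
Our results leave the following picture to be confirmed at intermediate intensities.

\begin{conj}\label{C}
For $r\le3$ and $\xi$ regular, the set of intensities for which the DSF is a tree is an interval $(\lambda_c,\infty)$. Whenever $\rho(\xi)>0$, bi-infinite branches exist for every $\lambda>0$.
\end{conj}

By Theorem \ref{T:main} and Proposition \ref{P:crit}, both statements reduce to estimates on the law of a single block.

\section{Appendix: geometric estimates}

\subsection{Proof of Lemma \ref{L:geo}}

(a) We have $B(e^{t\xi/2},t/2)\subset B_+(o,t)$. The bounds on the volume of balls are the G\"unther and Bishop comparison inequalities.

(b) Average the integrand over the rotations about $o$ of the non-Euclidean factor. The function $e^{\rho(H)}$ becomes Harish-Chandra's function $\Xi$, which satisfies $\Xi(e^u)\le C(1+\|u\|)^Ce^{-\rho(u)}$ for $u\in\fa^+$ \cite[Section 4.6]{GV}. In polar coordinates the volume has density at most $Ce^{2\rho(u)}$ on $\fa^+$. Hence
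\[
J(\theta)\le C\int_{\fa^+}(1+\|u\|)^Ce^{\rho(u)-\theta\|u\|}du<\infty.
\]

(c) Let $\|n\|_N$ be the distance from the identity for the left-invariant metric induced on $N$. It is subadditive, and $|n|\le\|n\|_N$. The conjugation $n\mapsto e^{-u}ne^u$ multiplies it by at most $e^{-\min_\alpha\alpha(u)}$. Along the geodesic from $o$ to $z=ne^{H(z)}$ we have $\|H\|\le|z|$, so \eqref{E:metric} gives $\|n\|_N\le e^{C|z|}$. Writing $z=e^{H(z)}\nu(z)$ with $\nu(z)\in N$, we get $\dev(z)\le\|\nu(z)\|_N\le e^{C|z|}$. It remains to observe that
\[
\nu(g_0\cdots g_k)=\prod_{i=0}^ke^{-u_i}\nu(g_i)e^{u_i},\qquad u_i=H(g_{i+1}\cdots g_k).
\]

(d) Choose a unit vector $Y_\alpha\in\fn_\alpha$ and set $\chi(\exp(Y)e^u)=\langle Y,Y_\alpha\rangle$. As $[\fn,\fn]\perp\fn_\alpha$, the restriction of $\chi$ to $N$ is a homomorphism, and $|\chi(n)|\le\|n\|_N$. The first two properties follow. Left translation by $\exp(xY_\alpha)$ preserves $H$ and $\mu$, adds $x$ to $\chi$, and changes $|z|$ by at most $|x|$. Taking $x=3j\eta$ for the integers $0\le j\le1/\eta$, we obtain at least $1/\eta$ disjoint copies of the set under study inside $\overline B(o,t+3)$. We conclude with (a). \qed

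\subsection{The degrees are finite}

By the Mecke formula, the mean number of points of $\cN$ whose parent lies in $B_1$ is at most
\[
\lambda\int\exp\big(-\lambda V((|z|-1)_+)\big)\,\mu(dz).
\]
This is finite by Lemma \ref{L:geo}(a), because $m\ge2$. By invariance, all degrees are a.s.\ finite.

\end{document}
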